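# A fusion category with no pivotal structure, and a cosemisimple Hopf algebra that is not cosovereign

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a fusion category over ℂ that has no pivotal structure, disproving a conjecture of Etingof, Nikshych and Ostrik. No fusion category in its Morita class is pivotal, although its Drinfeld center is modular. We deduce that a pivotal fusion category need not admit a spherical structure, and that pivotality is not Morita invariant. We also construct a finitely presented cosemisimple Hopf algebra with no sovereign character, answering a question raised by Bichon in 1999.

## 1. Introduction

A *pivotal* (or *sovereign*) structure on a rigid monoidal category is an isomorphism of tensor functors $\mathrm{id}\to(-)^{**}$. On a fusion category it defines dimensions $d(X)$, and it is *spherical* if $d(X)=d(X^*)$ for all $X$.

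Bichon [Bi] showed that the category of finite-dimensional comodules over a Hopf algebra is pivotal exactly when the Hopf algebra is *cosovereign*. This means that $S^2=\Phi*\mathrm{id}*\Phi^{-1}$ for some character $\Phi$.

In a semisimple tensor category every object is isomorphic to its double dual. The basic problem is whether these isomorphisms can be chosen compatibly with tensor products. It has been posed in three forms.

* Is every cosemisimple Hopf algebra cosovereign? [Bi, end of §4]
* Does every fusion category admit a pivotal structure? [ENO, Conjecture 2.8]
* Does every semisimple tensor category admit a pivotal, or a spherical, structure? [EGNO, Question 4.8.3]

**Previous results.** The answer is positive for compact quantum groups (Woronowicz [Wo]) and for finite-dimensional cosemisimple Hopf algebras in characteristic zero (Larson–Radford [LaR]). Etingof, Nikshych and Ostrik [ENO] proved that the *quadruple* dual of any fusion category is isomorphic to the identity as a tensor functor. They also proved that pseudo-unitary fusion categories, including all weakly integral ones, are spherical. Further special classes are known, such as near-group categories [Th]. Li and Ruan [LiR] recently reformulated the braided case of the conjecture as a positivity statement. To my knowledge, no counterexample to any of the three questions was known.

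**New results.** All three questions have negative answers.

Let $\mathcal C(\mathfrak g,k)$ be the modular category of integrable level $k$ modules over the affine Lie algebra of $\mathfrak g$. Put $\omega=e^{2\pi i/16}$, and fix $\gamma\in\mathrm{Aut}(\mathbb C)$ with $\gamma(\omega)=\omega^{11}$. Since $\sqrt2=\omega^2+\omega^{-2}$, we have
$$\gamma(\sqrt2)=-\sqrt2 .$$
Write $\mathcal C^\gamma$ for the category obtained by applying $\gamma$ to all structure constants of $\mathcal C$.

**Theorem A.** *The modular category*
$$\mathcal B=\mathcal C(\mathfrak{sp}_6,4)\boxtimes\mathcal C(\mathfrak{sp}_{14},8)^\gamma$$
*is braided equivalent to the Drinfeld center of a fusion category $\mathcal F$. No fusion category whose center is braided equivalent to $\mathcal B$ admits a pivotal structure. In particular, neither $\mathcal F$ nor any fusion category Morita equivalent to it is pivotal.*

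**Theorem B.**

1. *There is a pivotal fusion category over ℂ with no spherical structure.*
2. *There is a spherical fusion category over ℂ that is Morita equivalent to a non-pivotal one.*
3. *There is a spherical fusion category over ℂ with a tensor involution that preserves none of its pivotal structures.*
4. *Non-pivotal fusion categories exist over every algebraically closed field whose characteristic is zero or sufficiently large.*

**Theorem C.** *Over every algebraically closed field whose characteristic is zero or sufficiently large, there is a finitely presented cosemisimple Hopf algebra that is not cosovereign.*

The idea behind Theorem A is as follows. An Ising category has an object $\sigma$ whose pivotal dimension can be either $\sqrt2$ or $-\sqrt2$. Suitable conformal embeddings place Ising categories inside larger fusion categories in which the value $\sqrt2$ is forced. After conjugation by $\gamma$, the value $-\sqrt2$ is forced. We find one category of each kind whose Ising subcategories have opposite braidings, so that they can be glued along these subcategories. In the glued category, $\sigma$ would need to have both dimensions.

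Theorem C follows from a general construction, given in §6, that turns a non-pivotal fusion category into such a Hopf algebra.

The conjecture for *braided* fusion categories is not decided here. The category $\mathcal F$ has no braiding, since otherwise it would embed in its center, which is pivotal.

## 2. Results used

Until §6 the ground field is ℂ, unless stated otherwise. We write $\mathrm{Irr}(\mathcal C)$ for a set of representatives of the simple objects, and $\mathcal M^{\rm rev}$ for a braided category $\mathcal M$ with the reversed braiding. A pivotal structure on $\mathcal C$ restricts to every fusion subcategory. It also induces a pivotal structure on the center $\mathcal Z(\mathcal C)$, for which the forgetful functor preserves dimensions. Morita equivalent fusion categories have braided equivalent centers.

**(F1) Global dimension** [ENO, Theorems 2.3 and 2.15, Remark 2.5, Propositions 2.9 and 5.4]. Every fusion category $\mathcal C$, pivotal or not, has a global dimension $\dim\mathcal C$. It is a totally positive algebraic number, and $\dim\mathcal Z(\mathcal C)=(\dim\mathcal C)^2$. For any pivotal structure, $d$ is a ring homomorphism on the Grothendieck ring, and
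$$\dim\mathcal C=\sum_{Y\in\mathrm{Irr}(\mathcal C)}d(Y)d(Y^*).$$
For each $X\in\mathcal C$ there is an object $I(X)\in\mathcal Z(\mathcal C)$ with underlying object $\bigoplus_{Y\in \mathrm{Irr}(\mathcal C)} Y\otimes X\otimes Y^*$.

**(F2) Pivotal structures on a modular category** [EGNO, §8.10 and Lemma 8.22.9]. Let $\mathcal M$ be modular, with dimensions $d$ and twist $\theta$. For $g$ invertible and $X$ simple, let $\chi_g(X)$ be the scalar by which the double braiding acts on $g\otimes X$. Thus
$$\theta_{g\otimes X}=\theta_g\theta_X\chi_g(X).$$
The map $g\mapsto\chi_g$ is an isomorphism from the group of invertible objects onto $\mathrm{Aut}_\otimes(\mathrm{id}_{\mathcal M})$. Hence every pivotal structure on $\mathcal M$ is the given one multiplied by some $\chi_g$. If $\chi_g$ takes values in $\{\pm1\}$, the new structure is spherical, with dimensions $\chi_gd$ and twist $\chi_g\theta$.

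**(F3) Gauss sums** [Mü, Theorem 1.2]. The Gauss sum of a modular category is
$$\tau(\mathcal M)=\sum_{X\in\mathrm{Irr}(\mathcal M)}\theta_X\,d(X)^2 .$$
If $\mathcal C$ is spherical, then $\mathcal Z(\mathcal C)$ with the induced structure is modular, and $\tau(\mathcal Z(\mathcal C))=\dim\mathcal C$.

**(F4) Étale algebras** [DMNO, §§3–4, in particular Corollary 3.30]. Let $\mathcal M$ be a non-degenerate braided fusion category. Let $A\in\mathcal M$ be a connected étale algebra, that is, a commutative separable algebra with $\mathrm{Hom}(\mathbf 1,A)=\mathbb C$. None of the following statements involves a pivotal structure.

* (a) The $A$-modules form a fusion category $\mathcal M_A$, and the local modules form a non-degenerate braided fusion category $\mathcal M_A^0$. There is a braided equivalence $\mathcal Z(\mathcal M_A)\simeq\mathcal M\boxtimes(\mathcal M_A^0)^{\rm rev}$. On the factor $\mathcal M$, the forgetful functor is $X\mapsto X\otimes A$. Taking $A=\mathbf 1$ gives $\mathcal Z(\mathcal M)\simeq\mathcal M\boxtimes\mathcal M^{\rm rev}$, with forgetful functor $X\boxtimes Y\mapsto X\otimes Y$.
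* (b) A connected étale algebra $L$ in $\mathcal M_A^0$ is also a connected étale algebra in $\mathcal M$, and $\mathcal M_L^0=(\mathcal M_A^0)_L^0$.
* (c) For any fusion category $\mathcal C$, there is a connected étale algebra $L\in\mathcal Z(\mathcal C)$ with $\mathcal Z(\mathcal C)_L^0=\mathrm{Vec}$ and $\mathcal Z(\mathcal C)_L\simeq\mathcal C$. This equivalence identifies the free module functor with the forgetful functor.

**(F5) Affine Lie algebras** [BK; DMNO, §6; Fu]. The standard spherical structure of $\mathcal C(\mathfrak g,k)$ has $d=\mathrm{FPdim}$. The simple object $V_\lambda$ has twist $e^{2\pi ih_\lambda}$, and the Gauss sum is $e^{2\pi ic/8}\sqrt{\dim\mathcal C(\mathfrak g,k)}$ with the positive square root. Here
$$h_\lambda=\frac{(\lambda,\lambda+2\rho)}{2(k+h^\vee)},\qquad c=\frac{k\dim\mathfrak g}{k+h^\vee}.$$

For $\mathfrak g=\mathfrak{sp}_{2n}$ we have $h^\vee=n+1$, $\rho=(n,n-1,\dots,1)$ and $(\varepsilon_i,\varepsilon_j)=\delta_{ij}/2$. The simple objects are indexed by the integer sequences $k\ge\lambda_1\ge\dots\ge\lambda_n\ge0$, and the parity of $|\lambda|=\sum\lambda_i$ is a $\mathbb Z/2$-grading. The only invertible objects are $\mathbf 1$ and $J=V_{(k,\dots,k)}$. The formula above gives $h_J=nk/4$.

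**(F6) The adjoint conformal embedding** [KO; HKL; CKM; see DMNO, §6]. Let $N=\dim\mathfrak g$. The adjoint representation gives a conformal embedding of $\mathfrak g$ at level $h^\vee$ into $\mathfrak{so}_N$ at level $1$. It defines a connected étale algebra $A\in\mathcal C(\mathfrak g,h^\vee)$ and a braided equivalence
$$\mathcal C(\mathfrak g,h^\vee)_A^0\simeq\mathcal C(\mathfrak{so}_N,1).$$
Forgetting the $A$-action corresponds to restricting modules to the affine algebra of $\mathfrak g$.

**(F7) Ising categories** [DGNO, Appendix B; DMNO, §6]. An Ising category has simple objects $\mathbf 1,\psi,\sigma$, with $\psi\otimes\psi=\mathbf 1$ and $\sigma\otimes\sigma=\mathbf 1\oplus\psi$. There are exactly eight braided Ising categories up to braided equivalence, and all are non-degenerate. For odd $N\geq5$, the category $\mathcal I_N=\mathcal C(\mathfrak{so}_N,1)$ is an Ising category with $d(\sigma)=\sqrt2$ and $\theta_\sigma=\omega^N$.

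## 3. Construction of $\mathcal F$

**Lemma 3.1.** *There is a braided equivalence $\mathcal I_{105}^{\gamma}\simeq\mathcal I_{21}^{\rm rev}$.*

*Proof.* For a braided Ising category $\mathcal I$ with a pivotal structure, put $\kappa(\mathcal I)=d(\sigma)\theta_\sigma$. The only nontrivial tensor automorphism of the identity acts by $-1$ on $\sigma$. Multiplying the pivotal structure by it changes the signs of both $d(\sigma)$ and $\theta_\sigma$. So $\kappa$ depends only on the braided category.

The numbers $\kappa(\mathcal I_N)=\sqrt2\,\omega^N$, for $N$ odd, take eight different values. By (F7), the $\mathcal I_N$ therefore exhaust the braided Ising categories, and $\kappa$ is a complete invariant. Since $11\cdot105\equiv3\pmod{16}$,
$$\kappa(\mathcal I_{105}^\gamma)=\gamma(\sqrt2\,\omega^{105})=-\sqrt2\,\omega^{3}=\sqrt2\,\omega^{11}=\sqrt2\,\omega^{-21}=\kappa(\mathcal I_{21}^{\rm rev}).\qquad∎$$

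This equivalence does not preserve the given spherical structures: $\sigma$ has dimension $-\sqrt2$ on one side and $\sqrt2$ on the other.

For $n\in\{3,7\}$ put
$$\mathcal B_n=\mathcal C(\mathfrak{sp}_{2n},n+1),\qquad N_n=\dim\mathfrak{sp}_{2n}=n(2n+1).$$
Thus $N_3=21$, $N_7=105$ and $\mathcal B=\mathcal B_3\boxtimes\mathcal B_7^\gamma$. Let $A_n\in\mathcal B_n$ be the algebra of (F6), and put $A=A_3\boxtimes A_7^\gamma\in\mathcal B$. By Lemma 3.1 and (F4a),
$$\mathcal B_A^0\simeq\mathcal I_{21}\boxtimes\mathcal I_{105}^\gamma\simeq\mathcal I_{21}\boxtimes\mathcal I_{21}^{\rm rev}\simeq\mathcal Z(\mathcal I_{21}).$$

Let $L\in\mathcal B_A^0$ be the algebra of (F4c). As an object of $\mathcal B_A^0$,
$$L=(\mathbf 1\boxtimes\mathbf 1)\oplus(\psi\boxtimes\psi)\oplus(\sigma\boxtimes\sigma).$$
By (F4b), $L$ is a connected étale algebra in $\mathcal B$ with $\mathcal B_L^0=\mathrm{Vec}$. Define
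$$\mathcal F=\mathcal B_L .$$
By (F4a), $\mathcal F$ is a fusion category and $\mathcal Z(\mathcal F)\simeq\mathcal B$. This proves the first assertion of Theorem A.

## 4. Non-existence of a pivotal structure

### 4.1. Proof of Theorem A

**Proposition 4.1.** *Let $\mathcal M$ be a modular category in which every invertible object $g$ satisfies $g\otimes g\cong\mathbf 1$ and $\theta_g=1$. If $\mathcal M$ is braided equivalent to the center of a pivotal fusion category $\mathcal C$, then $\tau(\mathcal M)=\dim\mathcal C>0$.*

*Proof.* The pivotal structure of $\mathcal C$ induces one on $\mathcal M$. By (F2), it is the given structure multiplied by some $\chi_g$. Since $g\otimes g\cong\mathbf 1$, we have $\chi_g^2=1$, so the induced structure is spherical. Also $d(g)^2=1$. The Gauss sum of the induced structure is therefore
$$\sum_X\chi_g(X)\theta_X\,d(X)^2=\theta_g^{-1}\sum_X\theta_{g\otimes X}\,d(g\otimes X)^2=\tau(\mathcal M).$$

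Let $d_{\mathcal C}$ be the dimension function of $\mathcal C$. By (F1), the objects $I(X)$ and $I(X)^*$ have induced dimensions $d_{\mathcal C}(X)\dim\mathcal C$ and $d_{\mathcal C}(X^*)\dim\mathcal C$. These are equal because the induced structure is spherical. As $\dim\mathcal C\neq0$, the category $\mathcal C$ is spherical. By (F3), the Gauss sum of the induced structure is $\dim\mathcal C$. ∎

**Lemma 4.2.** *Every invertible object $g$ of $\mathcal B$ satisfies $g\otimes g\cong\mathbf 1$ and $\theta_g=1$. Moreover $\tau(\mathcal B)<0$.*

*Proof.* By (F5), $\mathcal B_n$ has exactly one nontrivial invertible object $J$, and $h_J=n(n+1)/4$. This equals $3$ for $n=3$ and $14$ for $n=7$. So $\theta_J=1$ in both cases, and the first assertion follows.

Let $D_n$ be the global dimension of the fusion category $(\mathcal B_n)_{A_n}$. It is totally positive by (F1). By (F1), (F4a) and (F6),
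$$D_n^2=\dim\mathcal B_n\cdot\dim\mathcal I_{N_n}=4\dim\mathcal B_n .$$
The central charge of $\mathcal B_n$ is $c=N_n/2$, so (F5) gives $\tau(\mathcal B_n)=\omega^{N_n}D_n/2$. Since $21+11\cdot105=1176\equiv8\pmod{16}$,
$$\tau(\mathcal B)=\tau(\mathcal B_3)\,\gamma\big(\tau(\mathcal B_7)\big)=\omega^{8}\,\frac{D_3\,\gamma(D_7)}4=-\frac{D_3\,\gamma(D_7)}4<0.\qquad∎$$

By Proposition 4.1 and Lemma 4.2, $\mathcal B$ is not the center of a pivotal fusion category. This completes the proof of Theorem A. ∎

The signs of the Galois conjugates of $\sqrt{\dim\mathcal B_n}$, which enter Lemma 4.2, are an instance of the Witt signatures of [NRWZ].

### 4.2. A second proof that $\mathcal F$ is not pivotal

This argument does not use Gauss sums, and it exhibits an object that would have two different dimensions.

The free module functor $G:\mathcal B\to\mathcal F$ is the composite of the tensor functors
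$$-\otimes A:\mathcal B\to\mathcal B_A,\qquad -\otimes_AL:\mathcal B_A\to\mathcal F .$$
On $\mathcal B_A^0\simeq\mathcal Z(\mathcal I_{21})$, the second functor is the forgetful functor to $\mathcal I_{21}$, by (F4c). So it sends $\sigma\boxtimes\mathbf 1$ and $\mathbf 1\boxtimes\sigma$ to isomorphic objects. Call this object $s$. It has $\mathrm{FPdim}(s)=\sqrt2$.

The lowest energy space of $\sigma\in\mathcal I_{N_n}$ is the spin representation of $\mathfrak{so}_{N_n}$. Its weights under $\mathfrak{sp}_{2n}$ are $\frac12\sum_{\alpha>0}\pm\alpha$, and the highest of these is $\rho$. Hence the restriction of $\sigma$ contains $V_\rho$. By adjunction, $\sigma$ is a direct summand of the free module $V_\rho\otimes A_n$. Therefore $s$ is a direct summand of both
$$Y_3=G(V_\rho\boxtimes\mathbf 1)\qquad\text{and}\qquad Y_7=G(\mathbf 1\boxtimes V_\rho^\gamma).$$

By (F2) and (F5), $\mathcal B_n$ has exactly two pivotal structures, and they differ on $V_\lambda$ by $(-1)^{|\lambda|}$. They agree on $V_\rho$, because $|\rho|$ is $6$ for $n=3$ and $28$ for $n=7$.

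Suppose that $\mathcal F$ has a pivotal structure, with dimension function $d$. Then $d\circ G$ is the dimension function of a pivotal structure on $\mathcal Z(\mathcal F)\simeq\mathcal B$. Tensor functors preserve Frobenius–Perron dimensions, so the preceding paragraph gives
$$d(Y_3)=\mathrm{FPdim}(Y_3),\qquad \gamma^{-1}\big(d(Y_7)\big)=\mathrm{FPdim}(Y_7).$$

Every ring homomorphism $e$ from the Grothendieck ring to ℂ satisfies $|e(Y)|\le\mathrm{FPdim}(Y)$, since $e(Y)$ is an eigenvalue of the fusion matrix of $Y$. So if $e(Y)=\mathrm{FPdim}(Y)$, the same equality holds for every direct summand of $Y$.

Taking $e=d$ and $Y=Y_3$ gives $d(s)=\sqrt2$. Taking $e=\gamma^{-1}\circ d$ and $Y=Y_7$ gives $d(s)=\gamma(\sqrt2)=-\sqrt2$. This is a contradiction. ∎

**Remark.** The construction and both proofs work unchanged when $(3,7)$ is replaced by any pair of positive integers congruent to it modulo $16$. This gives infinitely many Morita classes containing no pivotal category.

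## 5. Proof of Theorem B

Let $\mathcal F^{\rm piv}$ be the category of pairs $(X,f)$, where $X\in\mathcal F$ and $f:X\to X^{**}$ is an isomorphism. Its morphisms are the morphisms of $\mathcal F$ compatible with these isomorphisms. It is a rigid monoidal category, and the maps $f$ define a pivotal structure on it [Sh].

Let $\delta:\mathrm{id}\to(-)^{****}$ be the canonical tensor isomorphism. The pairs with $f^{**}f=\delta_X$ form the *sphericalization* $\widetilde{\mathcal F}$. It is a spherical fusion category, and it is the equivariantization of $\mathcal F$ under an action of $\mathbb Z/2$. Its simple objects are the two lifts $(X,\pm f)$ of each simple $X\in\mathcal F$. See [ENO, Remark 3.1] and [EGNO, §7.21].

Put $b=(\mathbf 1,-1)\in\widetilde{\mathcal F}$.

**Lemma 5.1.** *Every pivotal structure on $\widetilde{\mathcal F}$ has $d(b)=-1$.*

*Proof.* Let $a$ be a pivotal structure. The component $a_b$ is a scalar $\pm1$, equal to $d(b)$. Suppose it is $1$. Since $(X,-f)=b\otimes(X,f)$, we get $a_{(X,-f)}=a_{(X,f)}$ as morphisms of $\mathcal F$.

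For $X\in\mathrm{Irr}(\mathcal F)$, call this common morphism $\alpha_X$. By semisimplicity, the $\alpha_X$ extend to a natural isomorphism $\alpha:\mathrm{id}_{\mathcal F}\to(-)^{**}$. Decomposing into simple objects shows that $\alpha_X=a_{(X,f)}$ for every object $(X,f)$ of $\widetilde{\mathcal F}$. Every object of $\mathcal F$ has a lift, so $\alpha$ is monoidal. This contradicts Theorem A. ∎

**Proof of (1).** Put $h=(\mathbf 1,i)\in\mathcal F^{\rm piv}$. Tensoring with $h$ on either side sends $(X,f)$ to $(X,if)$, and $h\otimes h=b$. Hence
$$\mathcal P=\widetilde{\mathcal F}\oplus(h\otimes\widetilde{\mathcal F})$$
is a fusion subcategory of $\mathcal F^{\rm piv}$, and so is pivotal. By Lemma 5.1, every pivotal structure on $\mathcal P$ has $d(h)^2=d(b)=-1$. Then $d(h^*)=d(h)^{-1}=-d(h)$, so the structure is not spherical.

**Proof of (2).** The equivariantization $\widetilde{\mathcal F}=\mathcal F^{\mathbb Z/2}$ is Morita equivalent to the crossed product $\mathcal F\rtimes\mathbb Z/2$ [Ni, §3]. The crossed product contains $\mathcal F$, so it is not pivotal.

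**Proof of (3).** Let $u$ be the nontrivial simple object of $\mathrm{Vec}_{\mathbb Z/2}$. The spherical category $\widetilde{\mathcal F}\boxtimes\mathrm{Vec}_{\mathbb Z/2}$ has the tensor involution
$$(X,f)\boxtimes u^j\longmapsto(X,(-1)^jf)\boxtimes u^j .$$
It sends $\mathbf 1\boxtimes u$ to $b\boxtimes u$. By Lemma 5.1, these two objects have opposite nonzero dimensions in every pivotal structure.

**Proof of (4).** The category $\mathcal F$ is defined over a number field $K\subset\mathbb C$ [ENO, §2.7]. Choose bases of the multiplicity spaces, and choose left and right duality morphisms for the simple objects. For some integer $M\geq1$, the coefficients of these morphisms, and of the associativity and unit constraints and their inverses, lie in $\mathcal O=\mathcal O_K[1/M]$. Each homomorphism from $\mathcal O$ to an algebraically closed field $k$ then gives a fusion category $\mathcal F_k$.

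A pivotal structure on $\mathcal F_k$ is a family of nonzero scalars, one for each simple object, satisfying a fixed finite system of polynomial equations over $\mathcal O$. The system has no such solution in ℂ. By the Nullstellensatz, it generates the unit ideal of the Laurent polynomial ring over $K$. After enlarging $M$, the same holds over $\mathcal O$, so no $\mathcal F_k$ is pivotal. Finally, a homomorphism $\mathcal O\to k$ exists whenever $M\ne0$ in $k$. ∎

## 6. From fusion categories to Hopf algebras

The categories $\mathcal F_k$ all have the same number of simple objects. So Theorem C follows from Theorem B(4) and the next result.

**Theorem 6.1.** *Let $\mathcal C$ be a non-pivotal fusion category over an algebraically closed field $k$. Suppose that its number $r$ of simple objects is nonzero in $k$. Then there is a finitely presented cosemisimple Hopf algebra over $k$ that is not cosovereign.*

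We start from Hayashi's face algebra of $\mathcal C$ and freely identify some of its idempotents. This turns a weak Hopf algebra into an ordinary one. The construction is in the spirit of free wreath products [Bi2].

### 6.1. The face algebra

Put $\Gamma=\mathbb Z/r$. Let $\mathcal V$ be the category of finite-dimensional $\Gamma\times\Gamma$-graded vector spaces, with tensor product
$$(V\odot W)_{ac}=\bigoplus_bV_{ab}\otimes W_{bc}.$$
Its unit is $R=\bigoplus_a ke_a$, with $e_a$ in degree $(a,a)$. Duals are given by $(V^*)_{ab}=(V_{ba})^*$, and the usual identification $V=V^{**}$ is a pivotal structure on $\mathcal V$.

Label $\mathrm{Irr}(\mathcal C)$ by $\Gamma$ in any way. The action of $\mathcal C$ on itself gives a faithful tensor functor $U:\mathcal C\to\mathcal V$ [Ha; ENO, §2.5]. Identify $U(\mathbf 1)=R$. Since $V\odot W$ is a direct summand of the ordinary tensor product $V\otimes W$, we have a projection and an inclusion
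$$\mu:U(X)\otimes U(Y)\to U(X\otimes Y),\qquad \nu:U(X\otimes Y)\to U(X)\otimes U(Y).$$
For homogeneous vectors $v$ and $w$ of degrees $(a,b)$ and $(b',c)$, call $b'-b$ the *gap* of $v\otimes w$. Thus $V\odot W$ is the part of $V\otimes W$ of gap zero.

The face algebra of $U$ [Ha] is the coalgebra
$$E=\bigoplus_{X\in\mathrm{Irr}(\mathcal C)}U(X)^*\otimes U(X),$$
with the product recalled below. Every $U(X)$ is naturally an $E$-comodule. In a homogeneous basis, write its coaction as $v_j\mapsto\sum_iv_i\otimes t^X_{ij}$.

If $v_i$ and $v_j$ have degrees $(a,b)$ and $(c,d)$, say that $t^X_{ij}$ has *source* $(a,c)$ and *target* $(b,d)$. This gives a decomposition $E=\bigoplus_{x,y\in\Gamma^2}E_{xy}$ by source $x$ and target $y$.

Let $(w_l)$ be a homogeneous basis of $U(Y)$. The target of $t^X_{ij}$ equals the source of $t^Y_{lm}$ exactly when $v_i\otimes w_l$ and $v_j\otimes w_m$ both have gap zero. In that case the product is
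$$t^X_{ij}\,t^Y_{lm}=t^{X\otimes Y}_{(il),(jm)},$$
and otherwise it is zero. This product is associative. The coefficients $q_x$ of $R$, for $x\in\Gamma^2$, are orthogonal idempotents with sum $1$, and $E_{xy}=q_xEq_y$. A basis of $E$ consists of the $q_x$ together with
$$T=\{t^X_{ij}:X\in\mathrm{Irr}(\mathcal C),\ X\neq\mathbf 1\}.$$

### 6.2. The algebra $H$

Define $\pi:\Gamma^2\to\Gamma$ by $\pi(a,c)=a-c$. Let $H$ be the algebra generated by orthogonal idempotents $p_z$ ($z\in\Gamma$) with sum $1$, and by symbols $[t]$ depending linearly on $t\in E$, subject to
$$[q_x]=p_{\pi(x)},\qquad [t][t']=[tt']\quad\text{for }t\in E_{xy},\ t'\in E_{yy'}.\tag{1}$$
It is finitely presented. For $t\in E_{xy}$, the relations give
$$[t]=p_{\pi(x)}[t]\,p_{\pi(y)}.\tag{2}$$
Consequently,
$$[t^X_{ij}][t^Y_{lm}]=0\quad\text{unless }v_i\otimes w_l\text{ and }v_j\otimes w_m\text{ have the same gap.}\tag{3}$$

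Call a word $[t_1]\cdots[t_n]$, with $n\ge1$ and all $t_j\in T$, *reduced* if for each $j<n$ there is $z_j\in\Gamma\setminus\{0\}$ with
$$\mathrm{source}(t_{j+1})=\mathrm{target}(t_j)+(z_j,z_j).$$

**Lemma 6.2.** *The $p_z$ and the reduced words form a basis of $H$.*

*Proof.* Apply the diamond lemma [Be] to nonempty words in the letters $p_z$ and $[t]$, $t\in T$. For letters with $t\in E_{xy}$ and $t'\in E_{x'y'}$, use the rules
$$p_zp_{z'}\to\delta_{zz'}p_z,\qquad p_z[t]\to\delta_{z,\pi(x)}[t],\qquad [t]p_z\to\delta_{z,\pi(y)}[t],$$
$$[t][t']\to0\ \text{ if }\pi(y)\ne\pi(x'),\qquad [t][t']\to[tt']\ \text{ if }y=x'.$$
Here $[tt']$ is expanded as a linear combination of letters. All rules shorten words, and all ambiguities have length three.

The ambiguities containing a letter $p_z$ resolve because the rules preserve the images under $\pi$ of source and target, and kill products in which these images do not match. Consider an ambiguity $[t][t'][t'']$. If one of the two adjacent pairs has mismatched images under $\pi$, both reductions lead to $0$. Otherwise they lead to $[(tt')t'']$ and $[t(t't'')]$, which are equal.

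The irreducible words are those in the statement. The element $\sum p_z$ is an identity for the algebra defined by the rules, so that algebra is $H$. ∎

**Lemma 6.3.** *The formulas*
$$\Delta[t^X_{ij}]=\sum_l[t^X_{il}]\otimes[t^X_{lj}],\qquad\varepsilon[t^X_{ij}]=\delta_{ij}$$
*make $H$ a cosemisimple Hopf algebra. For each simple $X\ne\mathbf 1$, the $H$-comodule $U(X)$ is simple. For every $X$, the canonical isomorphism $U(X^*)\cong U(X)^*$ in $\mathcal V$ is $H$-colinear.*

*Proof.* **Bialgebra structure.** For $X=\mathbf 1$ the formulas read
$$\Delta p_z=\sum_{z'+z''=z}p_{z'}\otimes p_{z''},\qquad\varepsilon(p_z)=\delta_{z,0}.$$
They respect the relations among the $p_z$ and the first relation in (1).

For the second relation, suppose that $v_i\otimes w_l$ and $v_j\otimes w_m$ have gap zero. Then
$$\Delta[t^X_{ij}]\;\Delta[t^Y_{lm}]=\sum_{i',l'}[t^X_{ii'}][t^Y_{ll'}]\otimes[t^X_{i'j}][t^Y_{l'm}].$$
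By (3), only the terms in which $v_{i'}\otimes w_{l'}$ has gap zero survive. By (1), their sum is $\Delta[t^{X\otimes Y}_{(il),(jm)}]$. The check for $\varepsilon$ is immediate, and the coalgebra axioms hold on generators.

So $H$ is a bialgebra, and $U$ takes values in $H$-comodules. By (3), the decomposition of $U(X)\otimes U(Y)$ by gap is a decomposition into subcomodules. Together with (1), this shows that $\mu$ and $\nu$ are colinear.

**Cosemisimplicity.** Take objects $X_1,\dots,X_n\in\mathrm{Irr}(\mathcal C)\setminus\{\mathbf 1\}$ and nonzero elements $z_1,\dots,z_{n-1}\in\Gamma$. Let
$$W\subset U(X_1)\otimes\dots\otimes U(X_n)$$
be spanned by the basis tensors whose successive gaps are $z_1,\dots,z_{n-1}$. By (3), $W$ is a direct summand as a comodule.

The matrix coefficients of $W$ are pairwise distinct reduced words, and every reduced word is a coefficient of exactly one such $W$. By Lemma 6.2, the coalgebra $H$ is therefore the direct sum of $\mathrm{span}\{p_z\}$ and the full matrix coalgebras of the nonzero $W$.

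The first summand is dual to the group algebra $k\Gamma$, which is semisimple because $r\ne0$ in $k$. Hence $H$ is cosemisimple. Its simple comodules are the nonzero $W$ and the simple summands of $R$. The case $n=1$ shows that $U(X)$ is simple for simple $X\ne\mathbf 1$.

**Antipode.** The maps
$$\eta:k\to R,\quad 1\mapsto\sum_ae_a,\qquad\qquad\lambda:R\to k,\quad e_a\mapsto1$$
are colinear, because $\sum p_z=1$. Hence so are
$$\lambda\circ U(\mathrm{ev}_X)\circ\mu:\ U(X^*)\otimes U(X)\to k,\qquad \nu\circ U(\mathrm{coev}_X)\circ\eta:\ k\to U(X)\otimes U(X^*).$$
Under the canonical isomorphism $U(X^*)\cong U(X)^*$, these are the ordinary evaluation and coevaluation of vector spaces. So this isomorphism exhibits $U(X^*)$ as the left dual of the comodule $U(X)$. Applying the same argument to ${}^*X$ gives a right dual.

Every simple comodule is a direct summand of a tensor product of comodules $U(X)$. So all finite-dimensional comodules have left and right duals. A bialgebra with this property is a Hopf algebra with bijective antipode [Ul; Bi, Theorem 2.11]. ∎

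### 6.3. Proof of Theorem 6.1

Suppose that $\Phi:H\to k$ is a character with $S^2=\Phi*\mathrm{id}*\Phi^{-1}$. For a finite-dimensional comodule $V$, let $\varphi_V:V\to V$ be the coaction followed by $\mathrm{id}\otimes\Phi$. These maps are invertible and natural, and $\varphi_{V\otimes W}=\varphi_V\otimes\varphi_W$. The equation for $S^2$ says that $\varphi_V$ is colinear when regarded as a map $V\to V^{**}$.

There is a unique $z\in\Gamma$ with $\Phi(p_z)=1$. By (2), the map $\varphi_{U(X)}$ shifts degrees by $(z,z)$.

Let $\iota_X:U(X^{**})\to U(X)^{**}$ be the canonical isomorphism attached to the tensor functor $U:\mathcal C\to\mathcal V$. It is natural, monoidal and degree preserving, and it is colinear by Lemma 6.3. Hence
$$u_X=\iota_X^{-1}\circ\varphi_{U(X)}:\ U(X)\to U(X^{**})$$
is an isomorphism of comodules, natural in $X$.

Let $X\ne\mathbf 1$ be simple. Such an object exists because $\mathcal C$ is not pivotal. We have $X^{**}\cong X$, and the comodule $U(X)$ is simple. By Schur's lemma, $u_X=U(a_X)$ for an isomorphism $a_X:X\to X^{**}$ in $\mathcal C$. In particular $u_X$ preserves degrees, so $z=0$. It follows that $\varphi_R=\mathrm{id}$, so $u_{\mathbf 1}$ also comes from $\mathcal C$. By semisimplicity, $u=U(a)$ for a natural isomorphism $a:\mathrm{id}_{\mathcal C}\to(-)^{**}$.

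Since $\mu$ is colinear,
$$\varphi_{U(X\otimes Y)}\circ\mu=\mu\circ(\varphi_{U(X)}\otimes\varphi_{U(Y)}).$$
So the degree-preserving maps $\varphi_{U(X)}$ form a tensor automorphism of $U:\mathcal C\to\mathcal V$. The identification $V=V^{**}$ in $\mathcal V$ and the isomorphism $\iota$ are monoidal, so $u$ is monoidal. As $U$ is faithful, $a$ is monoidal.

Thus $a$ is a pivotal structure on $\mathcal C$, which is a contradiction. This proves Theorem 6.1, and with it Theorem C. ∎
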